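\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand\Q{\mathbb Q}
\newcommand\E{\mathbb E}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\nor{\operatorname{nor}}
\newcommand\wt{\operatorname{wt}}
\newcommand\ga{\alpha}
\newcommand\eps{\varepsilon}
\newcommand\ba{\mathbf a}
\newcommand\ii{\mathrm i}
\newcommand\cE{\mathcal E}
\newcommand\cD{\mathcal D}

\begin{document}
\title[The two-point function in every genus]
{The two-point function in every genus\\ and local limit laws for labelled maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Embedded plane trees encode distances in planar maps, and the exact laws
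known for their vertical profile go back to a product formula of Bouttier,
Di Francesco and Guitter. We extend this formula to all orientable
surfaces: we count the maps, and the bipartite quadrangulations, of given
genus and size with two marked vertices at a given distance. All genera are
governed by a single continued fraction. The result is derived from a
determinant that enumerates labelled maps with any number of faces.

We deduce a local limit law in every genus, and an explicit formula for the
law of the distance between two random points of any closed orientable
Brownian surface. It involves the energy levels of the quantum cubic
oscillator.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{map} is a connected graph with at least one edge, drawn on a closed
oriented surface so that all faces are discs. It is \emph{labelled} if each
vertex $v$ carries an integer $\ell(v)$ that changes by $0$ or $\pm1$ along
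every edge. The number of vertices with label $j$, as a function of $j$, is
the \emph{vertical profile}. A labelled map of genus $0$ with one face is an
embedded plane tree. For such trees, Bousquet-M\'elou and Janson \cite{BMJ}
proved that the rescaled profile converges to the density of the ISE; see
\cite{DJ} for general conditioned Galton--Watson trees.

The explicit laws known for this limit come from the exact generating
functions of \cite{BDG,BM}, which originate in the study of distances.
Indeed, labelled maps with one face encode pointed bipartite
quadrangulations of the same genus, and the profile then gives the number of
vertices at each distance from the marked point \cite{CS,CMS}.

Let $D_r^{(g)}(z)$ count the bipartite quadrangulations of genus $g$ with an
ordered pair of vertices at distance $r$, where $z$ marks faces. This series
is called the \emph{two-point function}. Equivalently, it sums the vertical
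profile at level $r$ over all labelled one-face maps of genus $g$ with least
label $1$. Define the power series $Z=z+7z^2+\cdots$ by
\begin{equation}\label{Z}
 z=\frac{Z(1+Z+Z^2)}{(1+4Z+Z^2)^2}.
\end{equation}
Bouttier, Di Francesco and Guitter \cite{BDG} discovered that
\begin{equation}\label{bdg}
 D_r^{(0)}=\log\frac{(1-Z^r)^2(1-Z^{r+3})}{(1-Z^{r-1})(1-Z^{r+2})^2},
 \qquad r\ge2.
\end{equation}
The scaling form had been predicted by Ambj{\o}rn and Watabiki \cite{AW}.
Formula \eqref{bdg} was later explained by continued fractions \cite{BG},
and extended to other families of planar maps \cite{AB,BFG}.

In positive genus the limit objects are well understood. Chapuy
\cite{Chapuy} used the local limit law of \cite{BMJ} to identify the
limiting profile as a biased ISE, and Bettinelli and Miermont \cite{BeMi}
proved convergence to the Brownian surfaces. Explicit laws have been much
harder to find. The usual method treats separately each \emph{scheme}, that
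is, each possible core of the labelled map, and the number of schemes grows
faster than exponentially with $g$. Guitter \cite{Guitter} carried this out
for the scaling limit on the torus. We know of no earlier analogue of
\eqref{bdg} for any $g\ge1$, and of no formula for the limit law when
$g\ge2$.

Our main result is an exact formula for $D_r^{(g)}$, for all $g$ at once.
It follows from a second result: the generating function of labelled maps,
with lower bounds on the labels of the faces, is the logarithm of a
determinant. Our third result is a local limit law for distances in every
genus, with an explicit density.

\begin{remark}
Each unrooted object is counted with weight $1/|\Aut|$, where $\Aut$ is its
automorphism group. This amounts to counting rooted objects and dividing by
twice the number of edges.
\end{remark}

The proof combines Miermont's bijection \cite{Mi} with two classical ideas.
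The first is the reduction of a chain of random matrices to free fermions
\cite{BIPZ,IZ,Mehta}. The second is to find a differential operator that
commutes with a given integral operator, as in \cite{SP}. In the physics
literature, geodesic distance has been interpreted as the time of stochastic
quantization \cite{JR}, which for a cubic matrix model is a problem of free
fermions \cite{MP}; see \cite{FL} for a recent related fermionization. This
picture guided us, but the proofs do not use it. The new point is that a
face of a labelled map can be treated as a fermion, created at the level of
its least label.

The results are stated in Sections \ref{Stwo}--\ref{Slocal}.
Section \ref{Sop} introduces the two commuting operators, and the proofs
occupy Sections \ref{Spfdet}--\ref{Spflocal}.

Until Section \ref{Spflocal} we work with formal power series. We write
$(x)_k=x(x+1)\cdots(x+k-1)$, and $\Delta$ denotes the Vandermonde product.
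The letters $c$ and $C$ in estimates denote positive constants that may
change from line to line.

\section{The two-point function}\label{Stwo}

A quadrangulation of genus $g$ with $n$ faces has $n+2-2g$ vertices. We give
weight $t$ to each face and $\ga$ to each unmarked vertex, and put
\[
 D_r:=\sum_{g\ge0}\ga^{-2g}D_r^{(g)}(t\ga)\in\Q[\ga][[t]].
\]
Thus $4n\,[t^n\ga^{n-2g}]D_r$ is the number of rooted bipartite
quadrangulations of genus $g$ with $n$ faces and an ordered pair of vertices
at distance $r$.

Let $\nu$ be a further indeterminate, and set $\beta_\nu:=t\nu(\nu+\ga)^2$.
By iteration, there is a unique $\eta\in t\Q[\ga,\nu][[t]]$ such that
\begin{equation}\label{cf}
 \eta=\cfrac{\beta_\nu}{\eta+1-\cfrac{\beta_{\nu-1}}{\eta+2-\cdots}}
 +\cfrac{\beta_{\nu+1}}{\eta-1-\cfrac{\beta_{\nu+2}}{\eta-2-\cdots}}\ .
\end{equation}
Put $h(\nu):=\nu+\eta=\nu+\beta_\nu-\beta_{\nu+1}+O(t^2)$, and define
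$\lambda(\nu)\in t\Q[\ga,\nu][[t]]$ by
\begin{equation}\label{lambda}
 t\frac{\partial\lambda}{\partial t}
 =-\frac1{4t}\frac{\partial h}{\partial\ga}-\nu-\frac{\ga+1}2.
\end{equation}
(The right-hand side has no constant term.) For integers $p>q$, let
\begin{equation}\label{Zpq}
 Z_{p,q}:=t^{p-q}(\ga+q+1)_{p-q}\,e^{\lambda(p)-\lambda(q)},
 \qquad
 w_{p,q}:=\frac{h'(p)h'(q)}{(h(p)-h(q))^2},
\end{equation}
where $h'=\partial h/\partial\nu$. Finally, define
\begin{equation}\label{Phi}
 \Phi_r:=\sum_{p\ge0}\sum_{q<0}w_{p,q}\,Z_{p,q}^{\,r},\qquad r\ge1.
\end{equation}
Only finitely many terms contribute to each power of $t$.

\begin{theorem}\label{T1}
For every $r\ge2$,
\begin{equation}\label{main}
\begin{split}
 D_r&=\Phi_{r-1}-2\Phi_r+2\Phi_{r+2}-\Phi_{r+3}\\
 &=\sum_{p\ge0}\sum_{q<0}w_{p,q}\,(1-Z_{p,q})^3(1+Z_{p,q})\,Z_{p,q}^{\,r-1}.
\end{split}
\end{equation}
\end{theorem}

The same series solve the problem for arbitrary maps. In genus $0$, the
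following is due to \cite{AB,BFG}.

\begin{corollary}\label{C1}
Give weight $t^n\ga^{n-2g}$ to a map of genus $g$ with $n$ edges. For every
$r\ge1$, the generating function of maps with an ordered pair of vertices at
distance $r$ is $\Phi_r-3\Phi_{r+1}+3\Phi_{r+2}-\Phi_{r+3}$.
\end{corollary}

In any fixed genus, the sum \eqref{Phi} can be evaluated in closed form. Let
\[
 \Theta:=\frac{Z(1+Z+Z^2)}{(1-Z^2)^5}.
\]

\begin{theorem}\label{T2}
We have $\Phi_r=\sum_{g\ge0}\ga^{-2g}\Phi_r^{(g)}(t\ga)$, where
$\Phi_r^{(0)}=-\log(1-Z^r)$ and, for $g\ge1$,
\begin{equation}\label{closed}
 \Phi_r^{(g)}=\Theta^{2g}\sum_{k\ge1}P_g\bigl(k,(1-Z)r\bigr)Z^{kr}.
\end{equation}
Here $P_g(k,s)$ is the polynomial with coefficients in $\Q[Z,Z^{-1}]$ given
by \eqref{Pg}. In particular, for $g\ge1$ and $r\ge2$, $D_r^{(g)}$ is a
polynomial in $r$ whose coefficients are fixed rational functions of $Z$ and
$Z^r$.
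\end{theorem}

For $g=0$ we obtain a new proof of \eqref{bdg}.

\begin{example}[{\bf The torus}]\label{Etorus}
With $y:=Z+1+Z^{-1}$,
\begin{multline*}
 \Phi_r^{(1)}=\frac{y^2}{(y-3)^4(y+1)^2}\sum_{k\ge1}Z^{kr}
 \biggl[\frac{r^2y^2(y+7)^2}{24}\,k(k^2-1)\\
 +\frac{ry}{Z^{-1}-Z}\Bigl(18y^2+31y+55
 +\frac{300+255y+171y^2+11y^3-y^4}{12}\,(k^2-1)\Bigr)\\
 -\frac{21y^4+40y^3+102y^2+21}{(y-3)(y+1)}\,k\biggr].
\end{multline*}
This gives $D_2^{(1)}=\frac{10}3z^3+\frac{377}4z^4+\cdots$ and
$D_3^{(1)}=\frac{31}2z^4+\cdots$, in agreement with a direct count. For
instance, there are $20$ rooted bipartite quadrangulations of the torus with
three faces. Each has two ordered pairs of vertices at distance $2$, and
$20\cdot2/12=10/3$.
\end{example}

\section{A determinant for labelled maps}\label{Sdet}

The \emph{cells} of a labelled map are its vertices and its faces. The
\emph{level} $\delta(v)$ of a vertex is its label. The level $\delta(f)$ of
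a face is the least label on its boundary, minus $1$.

Let $\ba=(a_1\le\dots\le a_N)$ be a list of integers, called \emph{walls},
and put $m(i):=\#\{j:a_j\le i\}$. A labelled map with $n$ edges, of any
genus, receives the weight
\begin{equation}\label{wt}
 \wt_{\ba}:=t^n\prod_{v}\bigl(\ga+m(\delta(v))\bigr)\prod_{f}m(\delta(f)).
\end{equation}
Let $\mathbf0$ be the list of $N$ zeros, and define
\[
 W(\ba):=\sum_{\text{labelled maps}}\frac{\wt_{\ba}-\wt_{\mathbf0}}{|\Aut|}.
\]
For each $n$, only finitely many terms are non-zero. Indeed, both weights
vanish if the least label is very negative, and they agree if it is very
large.

For integers $\nu\ge0$, put
\begin{equation}\label{Lambda}
 \Lambda_\nu:=t^\nu(\ga+1)_\nu\,e^{\lambda(\nu)},
\end{equation}
so that $Z_{p,q}=\Lambda_p/\Lambda_q$ when $p>q\ge0$. Let
$l_j:=\#\{i<j:a_i=a_j\}$, and
\[
 \cD(\ba):=\det\Bigl(h(\nu)^{l_j}\,\Lambda_\nu^{-a_j}\Bigr)
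 _{0\le\nu<N,\ 1\le j\le N}.
\]
For a non-zero Laurent series $A$ in $t$, we denote by $\nor A$ the series
$A$ divided by its term of lowest order.

\begin{theorem}\label{T3}
For every integer $\ga\ge0$ and every list of walls,
\[
 e^{W(\ba)}=\nor\frac{\cD(\ba)}{\Delta\bigl(h(0),\dots,h(N-1)\bigr)}.
\]
\end{theorem}

\begin{remark}
The coefficients of $W(\ba)$ are polynomials in $\ga$ and in the
multiplicities of the walls, so the theorem determines these polynomials.
By Lemma \ref{Lbij}, it therefore determines, for all $g$ and $k$ and all
integers $\delta_1,\dots,\delta_k$, the number of quadrangulations with $k$
distinct marked vertices satisfying \eqref{lip}. Theorem \ref{T1} comes from
the case $k=2$.
\end{remark}

\section{Local limit results}\label{Slocal}

Let $b$ and $b^*$ satisfy $[b,b^*]=1$. Let $\cE(\nu)$ be the perturbation
series in $\gamma$ for the $\nu$th eigenvalue of the cubic oscillator
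$b^*b+\sqrt\gamma\,(b+b^*)^3$; its construction is recalled in Section
\ref{Sgenus}. The coefficients are polynomials in $\nu$. With
$\mu=\nu+\frac12$,
\[
 \cE(\nu)=\nu-\gamma\bigl(30\mu^2+\tfrac72\bigr)
 -\gamma^2\bigl(2820\mu^3+1155\mu\bigr)+\cdots.
\]
For $\operatorname{Re}s>0$, define
\begin{equation}\label{U}
 U_g(s):=[\gamma^{2g}]\,
 \Bigl(\sum_{p\ge0}\cE'(p)e^{-s\cE(p)}\Bigr)
 \Bigl(\sum_{q<0}\cE'(q)e^{s\cE(q)}\Bigr).
\end{equation}
The sums converge for each power of $\gamma$, and $U_g$ is a polynomial in
$s$ and $1/(e^s-1)$.

By Bender and Canfield \cite{BC}, the number of rooted bipartite
quadrangulations of genus $g$ with $n$ faces, which is also the number of
rooted maps of genus $g$ with $n$ edges, is asymptotic to
\begin{equation}\label{tg}
 t_g\,n^{5(g-1)/2}\,12^n,\qquad t_g>0,
\end{equation}
with $t_0=2/\sqrt\pi$ and $t_1=1/24$. Choose one of these quadrangulations
uniformly, and let $d_n$ be the distance between two independent uniform
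vertices.

Let $\Gamma$ be the contour that comes from infinity along
$\arg\zeta=-3\pi/4$, follows the unit circle counterclockwise, and leaves
along $\arg\zeta=3\pi/4$. For $x>0$, put
\begin{equation}\label{pg}
 p_g(x):=-\frac{48\sqrt6}{55296^{\,g}\,t_g}\cdot\frac1{2\pi\ii}
 \int_\Gamma e^\zeta\,\zeta^{(3-10g)/4}\,
 U_g'\bigl(\sqrt6\,x\zeta^{1/4}\bigr)\,d\zeta.
\end{equation}

\begin{theorem}\label{T4}
Fix $g\ge0$. As $n\to\infty$,
\[
 n^{1/4}\,\mathbb P(d_n=r)-p_g(rn^{-1/4})\longrightarrow0,
\]
uniformly for $rn^{-1/4}$ in compact subsets of $(0,\infty)$.
\end{theorem}

We normalize the Brownian surface of genus $g$ as the
Gromov--Hausdorff--Prokhorov limit of these quadrangulations with distances
divided by $n^{1/4}$. (The distances in \cite{BeMi} carry a further factor
$(9/8)^{1/4}$.)

\begin{corollary}\label{C2}
The distance between two independent uniform points of the Brownian surface
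of genus $g$ has density $p_g$.
\end{corollary}

\begin{example}[{\bf The sphere and the torus}]
We have $U_0(s)=1/(4\sinh^2(s/2))$, as in \cite{AW,BDG}. On the torus,
\[
 U_1(s)=\frac{d^2}{ds^2}\sum_{k\ge1}
 \bigl(150s^2k(k^2-1)+s(1410k^2+450)-3720k\bigr)e^{-ks}.
\]
The poles at $s=0$ cancel, and $U_1(0)=48$. Hence \eqref{pg} gives
$\int_0^\infty p_1=48\cdot48\cdot24/55296=1$, as it should.
\end{example}

\begin{remark}
By \cite{Chapuy}, the limiting profile in genus $g$ is the ISE, rescaled,
shifted so that its support starts at $0$, and biased by
$(\int f_{\mathrm{ISE}}^3)^g$. Thus \eqref{pg} also computes the mean of the
shifted ISE density under each of these biases.
\end{remark}

\section{Two commuting operators}\label{Sop}

Let $\E$ be the linear functional on polynomials in $\xi$ with
$\E\xi^j=(\ga+1)_j$. For real $\ga>-1$, it is the expectation for the
density $\xi^\ga e^{-\xi}/\Gamma(\ga+1)$. One checks on monomials that
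\begin{equation}\label{ibp}
 \E\bigl[\xi F'(\xi)+(\ga+1-\xi)F(\xi)\bigr]=0.
\end{equation}
On $\mathcal R:=\Q[\ga][x][[t]]$, with $\partial=\partial/\partial x$,
define
\begin{align*}
 \langle f_1,f_2\rangle&:=\E\bigl[e^{t\xi^2/2}f_1(\xi)f_2(\xi)\bigr],\\
 Tf(x)&:=\E\bigl[e^{t\xi^2/2+tx\xi}f(\xi)\bigr],\\
 H&:=-x\partial^2-(\ga+1-x+tx^2)\partial-t(\ga+1)x.
\end{align*}

\begin{lemma}\label{Lcomm}
The operators $T$ and $H$ are symmetric for this bilinear form. Moreover,
$HT=TH$ and $\partial T=tTx$.
\end{lemma}

\begin{proof}
The symmetry of $T$ and the last identity are immediate. By \eqref{ibp} with
$F=e^{t\xi^2/2}f_1'f_2$,
\[
 \langle Hf_1,f_2\rangle
 =\langle xf_1',f_2'\rangle-t(\ga+1)\langle xf_1,f_2\rangle,
\]
so $H$ is symmetric. Further,
\[
 He^{tx\xi}=-\bigl(t^2x\xi(x+\xi)-tx\xi+t(\ga+1)(x+\xi)\bigr)e^{tx\xi}
\]
is symmetric in $x$ and $\xi$. In $HTf$ we may therefore let $H$ act on the
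variable $\xi$ of the kernel, and then move it onto $f$.
\end{proof}

\begin{remark}
If the edges with increment $0$ have their own weight $t'$, then
$e^{t\xi^2/2}$ becomes $e^{t'\xi^2/2}$. Comparing coefficients shows that a
symmetric second-order operator with the above property of the kernel exists
only for $t'=t$ and $t'=0$. These are the two families of plane trees that
are solved in \cite{BM}.
\end{remark}

\begin{lemma}\label{Leig}
For each integer $\nu\ge0$ there is $e_\nu\in\mathcal R$, congruent modulo
$t$ to the monic Laguerre polynomial of degree $\nu$, such that
\[
 He_\nu=h(\nu)e_\nu,\qquad Te_\nu=\Lambda_\nu e_\nu.
\]
Moreover, $e_\nu^{(l)}(0)=e_\nu(0)\,\pi_l(h(\nu))$, where $\pi_l$ is a
polynomial of degree $l$, independent of $\nu$, with leading coefficient
$(-1)^l/(\ga+1)_l$.
\end{lemma}

\begin{proof}
Write $h=h(\nu)$. For $e=\sum c_jx^j$, the equation $He=he$ reads
\begin{equation}\label{rec}
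 (h-j)c_j+(j+1)(j+1+\ga)c_{j+1}+t(j+\ga)c_{j-1}=0,\qquad j\ge0,
\end{equation}
with $c_{-1}=0$. This proves the last assertion by induction on $l$.

To solve \eqref{rec}, define continued fractions by
\[
 u_j=h-j-\frac{\beta_{j+1}}{u_{j+1}}\quad(j>\nu),\qquad
 v_j=h-j-\frac{\beta_j}{v_{j-1}}\quad(0\le j<\nu),
\]
where $v_0=h$ because $\beta_0=0$. They are invertible, with constant term
$\nu-j$. Put $c_\nu=1$, and
\[
 c_j=-\frac{t(j+\ga)}{u_j}\,c_{j-1}\quad(j>\nu),\qquad
 c_j=-\frac{(j+1)(j+1+\ga)}{v_j}\,c_{j+1}\quad(j<\nu).
\]
Then \eqref{rec} holds for $j\ne\nu$, and for $j=\nu$ it is \eqref{cf}. This
defines $e_\nu$. Modulo $t$, it is a monic polynomial eigenfunction of the
Laguerre operator, of degree $\nu$.

It follows that every element of $\mathcal R$ has a unique $t$-adically
convergent expansion in the $e_\nu$. The eigenvalues $h(\nu)$ are distinct
modulo $t$, so Lemma \ref{Lcomm} gives $Te_\nu=\Lambda e_\nu$ for some
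series $\Lambda$. The coefficient of $x^\nu$ in this identity is
\[
 \Lambda=\frac{t^\nu}{\nu!}\langle x^\nu,e_\nu\rangle
 =t^\nu\bigl((\ga+1)_\nu+O(t)\bigr),
\]
since the monic Laguerre polynomial has squared norm $\nu!\,(\ga+1)_\nu$.

For an operator $A$, put
$\overline A=\langle e_\nu,Ae_\nu\rangle/\langle e_\nu,e_\nu\rangle
\in\Q(\ga)[[t]]$. The relation $\partial T=tTx$ gives
$\overline\partial=t\overline x$. Differentiate $He_\nu=he_\nu$ with respect
to $\ga$ and pair with $e_\nu$. This yields
\[
 \partial h/\partial\ga=-\overline\partial-t\overline x=-2t\overline x.
\]
Next, $t\,\partial T/\partial t=\frac t2Tx^2+x\partial T$. The same argument,
followed by \eqref{ibp} with $F=e^{t\xi^2/2}e_\nu^2$, gives
\[
 t\frac{\partial\log\Lambda}{\partial t}
 =\frac t2\overline{x^2}+\overline{x\partial}
 =\frac{\overline x-\ga-1}2
 =-\frac1{4t}\frac{\partial h}{\partial\ga}-\frac{\ga+1}2.
\]
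By \eqref{lambda} and \eqref{Lambda}, $\Lambda=\Lambda_\nu$.
\end{proof}

\section{A chain of matrices: Proof of Theorem \ref{T3}}\label{Spfdet}

In this section $\ga\ge0$ is an integer. We write $A\doteq B$ if $A=ct^kB$
for a non-zero rational $c$ and an integer $k$.

Fix $L\ge\max(a_N,0)$. For $i\le L$, let $\phi_i$ be independent matrices
with $m(i-1)$ rows, $\ga+m(i)$ columns, and independent standard complex
Gaussian entries. Put $S_i:=\phi_i\phi_i^*$. When two such matrices are
multiplied, the smaller is placed in the upper left corner and completed by
zeros. Expanding in $t$ before taking expectations, define
\[
 \Xi_L(\ba):=\E\exp\Bigl(\frac t2\sum_{i\le L}\Tr S_i^2
 +t\sum_{i<L}\Tr S_iS_{i+1}\Bigr).
\]

\begin{lemma}\label{Lwick}
The series $\log\Xi_L(\ba)$ is the sum of $\wt_{\ba}/|\Aut|$ over the
labelled maps whose labels are all at most $L$.
\end{lemma}

\begin{proof}
The exponent is $\frac t2\sum\Tr S_iS_j$, summed over ordered pairs with
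$i,j\le L$ and $|i-j|\le1$. Regard each such trace as an edge made of two
half-edges, labelled $i$ and $j$. The coefficient of $t^n$ is then
$1/(2^nn!)$ times a sum over the labellings of $2n$ half-edges, which are
paired into edges by a fixed involution $\iota$.

By Wick's formula, the expectation of the product of traces is a sum over
the label-preserving permutations $\sigma$ of the half-edges. Here $\sigma$
matches the factors $\phi$ with the factors $\phi^*$. The pair
$(\sigma,\iota)$ describes a disjoint union of labelled maps, whose vertices
are the cycles of $\sigma$.

The column index is constant around each vertex $v$, and takes
$\ga+m(\delta(v))$ values. The row index is constant around each face $f$.
It is at most $m(i-1)$ for every label $i$ on that face, and so takes
$m(\delta(f))$ values. This is the weight \eqref{wt}. The centralizer of
$\iota$ has order $2^nn!$, so each union of maps is counted with the factor
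$1/|\Aut|$. The logarithm selects the connected ones.
\end{proof}

\begin{lemma}\label{Lchain}
We have
\[
 \Xi_L(\ba)\doteq
 \det\Bigl(\bigl(\partial^{l_j}T^{L-a_j}x^k\bigr)(0)\Bigr)
 _{0\le k<N,\ 1\le j\le N}.
\]
\end{lemma}

\begin{proof}
For a Hermitian matrix $S$ of size $m(i)$, define $\Psi_i(S)$ by $\Psi_L=1$
and
\begin{equation}\label{Psi}
 \Psi_{i-1}(S)=\E\Bigl[e^{t\Tr SS_i+\frac t2\Tr S_i^2}\,
 \Psi_i(S_i\oplus0)\Bigr].
\end{equation}
The constant $\Psi_{a_1-1}$ equals $\Xi_L(\ba)$. We claim that, if $S$ has
eigenvalues $s_1,\dots,s_{m(i)}$, then
\begin{equation}\label{claim}
 \Psi_i(S)\doteq\frac1{\Delta(s)}
 \det\Bigl[\,(T^{L-i}x^k)(s_j)\Bigm|
 (\partial^{l_j}T^{L-a_j}x^k)(0)\,\Bigr].
\end{equation}
The rows are indexed by $0\le k<N$. The columns of the first block are
indexed by $j\le m(i)$, and those of the second by $j>m(i)$. For $i=L$ this
is Vandermonde's formula, and for $i=a_1-1$ it is the lemma.

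Assume \eqref{claim} for $i$. Put $n=m(i-1)$ and $\mu=m(i)-n$, and let
$\xi_1,\dots,\xi_n$ be the eigenvalues of $S_i$. To evaluate
$\Psi_i(S_i\oplus0)$, we let $\mu$ of the variables in \eqref{claim} tend to
$0$. Up to a constant factor, their columns become the derivatives of orders
$0,\dots,\mu-1$ at $0$. These are the columns that the claim prescribes for
the walls equal to $i$. The denominator becomes $\Delta(\xi)\prod\xi_j^\mu$.
If $n=0$, this completes the step.

Otherwise, $S_i$ is a unitarily invariant Wishart matrix with $n+\ga+\mu$
degrees of freedom. Its eigenvalues have a density proportional to
$\Delta(\xi)^2\prod\xi_j^{\ga+\mu}e^{-\xi_j}$; see e.g.\
\cite[Chapter 3]{Forrester}. The Harish-Chandra--Itzykson--Zuber formula
\cite{IZ} states that
\[
 \int_{U(n)}e^{t\Tr(SU\operatorname{diag}(\xi)U^*)}\,dU
 \doteq\frac{\det(e^{ts_a\xi_b})_{a,b\le n}}{\Delta(s)\Delta(\xi)}.
\]
When these expressions are inserted in \eqref{Psi}, the factors
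$\Delta(\xi)$ and $\xi_j^\mu$ cancel. What remains is $1/\Delta(s)$ times
the integral of a product of two determinants against
$\prod\xi_j^\ga e^{-\xi_j+t\xi_j^2/2}\,d\xi_j$. Expand
$\det(e^{ts_a\xi_b})$ and integrate the other determinant column by column.
The $n!$ terms are equal, and in each of them $T$ has been applied to the
$n$ variable columns. This is \eqref{claim} for $i-1$.
\end{proof}

We now let $L\to\infty$. Note first that $\cD(\ba)\ne0$. To see this, expand
it along the blocks of equal walls. There is a unique term of lowest order
in $t$, in which smaller walls receive smaller indices $\nu$. Its
coefficient is non-zero, since each block contributes a Vandermonde
determinant in the $h(\nu)=\nu+O(t)$.

Write $x^k=\sum_\nu c_{k\nu}e_\nu$. By Lemmas \ref{Leig} and \ref{Lchain}
and the Cauchy--Binet formula,
\[
 \Xi_L(\ba)\doteq\sum_{I}\det(c_{k\nu})_{k<N,\,\nu\in I}\,
 \det\bigl(\Lambda_\nu^{L-a_j}e_\nu^{(l_j)}(0)\bigr)_{\nu\in I,\,j\le N},
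\]
where $I$ runs over the sets of $N$ non-negative integers.

For $I=\{0,\dots,N-1\}$, the first determinant is $1+O(t)$. By the last part
of Lemma \ref{Leig} and column operations, the second is a non-zero rational
multiple of
\[
 \cD(\ba)\prod_{\nu<N}e_\nu(0)\Lambda_\nu^L.
\]
Since $e_\nu(0)=(-1)^\nu(\ga+1)_\nu+O(t)$, this term has order
$L\binom N2+O(1)$ in $t$. Every other term has order at least
$(L-a_N)\bigl(\binom N2+1\bigr)$, and is thus negligible.

The series $\Xi_L$ have constant term $1$. Hence, coefficient by
coefficient,
\[
 \frac{\Xi_L(\ba)}{\Xi_L(\mathbf0)}\longrightarrow
 \nor\frac{\cD(\ba)}{\cD(\mathbf0)}.
\]
By Lemma \ref{Lwick}, the same ratio tends to $e^{W(\ba)}$. Finally,
$\cD(\mathbf0)$ is the Vandermonde determinant in the statement.
\qed

\section{Two walls: Proofs of Theorem \ref{T1} and Corollary \ref{C1}}
\label{Spftwo}

\subsection{Miermont's bijection}

A \emph{height function} on a quadrangulation $Q$ is an integer function
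$\ell$ on its vertices that changes by exactly $\pm1$ along each edge. Around
a face, its values are either $(i,i+1,i,i+1)$ or $(i,i+1,i+2,i+1)$. In the
first case, draw an edge between the two corners with value $i+1$. In the
second, draw an edge from the corner with value $i+2$ to the next corner
clockwise.

Miermont \cite[Theorem 4]{Mi} proved that the new edges form a labelled map,
and that this is a bijection from the pairs $(Q,\ell)$ of genus $g$ with $n$
faces onto the labelled maps of genus $g$ with $n$ edges. The local minima
of $\ell$ become the faces, and the other vertices of $Q$ become the
vertices. In both cases, the level of the cell is the value of $\ell$ at the
corresponding vertex of $Q$. The construction is canonical, and so preserves
automorphism groups. (In \cite{Mi}, $\ell$ is specified by its local minima
and its values there.)

\begin{lemma}\label{Lbij}
Fix integers $\delta_1,\dots,\delta_k$. The labelled maps with $k$ distinct
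marked cells of levels $\delta_1,\dots,\delta_k$, such that every face is
marked, correspond bijectively to the bipartite quadrangulations with $k$
distinct marked vertices satisfying
\begin{equation}\label{lip}
 d(v_i,v_j)\ge|\delta_i-\delta_j|,\qquad
 d(v_i,v_j)\equiv\delta_i-\delta_j\pmod 2.
\end{equation}
\end{lemma}

\begin{proof}
The marked labelled maps correspond to the height functions with
$\ell(v_i)=\delta_i$ whose local minima all lie among the $v_i$. Such a
function forces \eqref{lip}. By following descending paths, we see that it
equals $\min_i(\delta_i+d(v_i,\cdot))$. Conversely, under \eqref{lip} this
formula defines a height function with the required properties.
\end{proof}

For $j\in\mathbb Z$, let $G_j$ count the triples $(Q,v,v')$ with $v\ne v'$,
$d(v,v')\ge|j|$ and $d(v,v')\equiv j\pmod2$, with weight $t^n\ga^{n-2g}$.
For $r\ge1$, let $W_r$ be the series $W(\ba)$ with $M$ walls at $0$ and $M'$
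walls at $r$. Its coefficients are polynomials in $\ga$, $M$ and $M'$.

The coefficient of $MM'$ in \eqref{wt} marks two distinct cells, of levels
$\delta\ge0$ and $\delta'\ge r$, in such a way that every face is marked.
Each remaining vertex has weight $\ga$. Taking the second difference in $r$
replaces $\mathbf1_{\delta'\ge r}$ by
$\mathbf1_{\delta'=r-1}-\mathbf1_{\delta'=r}$. Lemma \ref{Lbij} thus gives,
for $r\ge2$,
\begin{equation}\label{GW}
 [MM']\,(W_{r-1}-2W_r+W_{r+1})
 =\sum_{j\le r-1}G_j-\sum_{j\le r}G_j=-G_r.
\end{equation}

\subsection{Expanding the determinant}

Let $M$ and $M'$ be positive integers, and write $h_\nu=h(\nu)$. Put
$J=\{0,\dots,M+M'-1\}$ and $I_0=\{0,\dots,M-1\}$. For $I\subset J$ with
$|I|=M$, let
\[
 c(I):=\prod_{\nu\in I}\ \prod_{\nu'\in J\setminus I}(h_{\nu'}-h_\nu).
\]
Multiply row $\nu$ of $\cD(\ba)$ by $\Lambda_\nu^r$, and expand along the
first $M$ columns. Each minor is a Vandermonde determinant, so
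\[
 \frac{\cD(\ba)}{\cD(\mathbf0)}
 =\prod_{\nu\in J}\Lambda_\nu^{-r}\,
 \sum_I\frac1{c(I)}\prod_{\nu\in I}\Lambda_\nu^r.
\]
The term $I_0$ has the lowest order. By Theorem \ref{T3}, $W_r$ is therefore
an affine function of $r$ plus $\log\Sigma_r$, where
\begin{equation}\label{Sigma}
 \Sigma_r:=\sum_I\frac{c(I_0)}{c(I)}\,
 \frac{\prod_{\nu\in I}\Lambda_\nu^r}{\prod_{\nu\in I_0}\Lambda_\nu^r}.
\end{equation}

\begin{lemma}\label{Lhook}
The coefficients of $\Sigma_r$ are polynomials in $\ga$, $M$ and $M'$, and
\[
 \Sigma_r\equiv1-MM'\,\Phi_r\pmod{M^2M',\ MM'^2}.
\]
\end{lemma}

\begin{proof}
Write $h(x)-h(x')=(x-x')e^{\kappa(x,x')}$. Then
$\kappa\in t\Q[\ga,x,x'][[t]]$ is symmetric, and $e^{\kappa(x,x)}=h'(x)$.

Suppose first that $I$ is obtained from $I_0$ by replacing $a=M+q$ with
$b=M+p$, where $-M\le q<0\le p<M'$. Then $c(I_0)/c(I)$ equals
\[
 R_{p,q}:=-\prod_{\nu\in I_0\setminus\{a\}}\frac{h_b-h_\nu}{h_a-h_\nu}
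 \prod_{\nu\in J\setminus(I_0\cup\{b\})}\frac{h_\nu-h_a}{h_\nu-h_b}.
\]
Separating the integer factors from the exponentials, we find
\begin{equation}\label{R}
 R_{p,q}=\frac{(-1)^{p-q}\prod_{i=q+1}^p(M+i)(M'-i)}
 {\bigl((p-q)\,p!\,(-q-1)!\bigr)^2}\;e^{K},
\end{equation}where
\begin{multline*}
 K=\kappa(a,a)+\kappa(b,b)-2\kappa(a,b)\\
 +\sum_{\nu=0}^{M-1}\bigl(\kappa(b,\nu)-\kappa(a,\nu)\bigr)
 -\sum_{\nu=M}^{M+M'-1}\bigl(\kappa(b,\nu)-\kappa(a,\nu)\bigr).
\end{multline*}

Now fix any $p\ge0>q$. The coefficients of $K$ are polynomials in $M$ and
$M'$, and the two sums vanish at $M=M'=0$. Hence \eqref{R} defines a series
with polynomial coefficients. It vanishes for positive integers $M,M'$ with
$q<-M$ or $p\ge M'$. It is divisible by $MM'$, because of the factor $i=0$.
At $M=M'=0$, the factors with $i\ne0$ multiply to
$(-1)^{p-q-1}(p!\,(-q-1)!)^2$. Consequently,
\begin{equation}\label{Rlin}
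 [MM']\,R_{p,q}
 =-\frac{e^{\kappa(p,p)+\kappa(q,q)-2\kappa(p,q)}}{(p-q)^2}=-w_{p,q}.
\end{equation}

In general, $I$ is obtained by replacing $a_i=M+q_i$ with $b_i=M+p_i$ for
$1\le i\le s$, where $q_s<\dots<q_1<0\le p_1<\dots<p_s$. Comparing factors,
we see that its term in \eqref{Sigma} is
\[
 \prod_{i=1}^sR_{p_i,q_i}\,Z_{b_i,a_i}^{\,r}\;
 \prod_{i<j}\biggl(\frac{(h_{b_i}-h_{b_j})(h_{a_i}-h_{a_j})}
 {(h_{b_i}-h_{a_j})(h_{b_j}-h_{a_i})}\biggr)^2.
\]
The last product is a constant independent of $M$, times an exponential of
values of $\kappa$. The whole term thus has polynomial coefficients, is
divisible by $(MM')^s$, and has order at least $r\sum(p_i-q_i)$ in $t$. It
vanishes if some $a_i$ or $b_i$ lies outside $J$.

We may therefore sum over all sequences $(p_i,q_i)$, with no restriction
involving $M$ or $M'$. Only $s=0$ and $s=1$ contribute to the congruence,
which now follows from \eqref{Rlin}.
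\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The second differences of $W_r$ and $\log\Sigma_r$ agree for all positive
integers $\ga,M,M'$, and hence as polynomials. By \eqref{GW} and Lemma
\ref{Lhook},
\begin{equation}\label{GPhi}
 G_r=\Phi_{r-1}-2\Phi_r+\Phi_{r+1},\qquad r\ge2.
\end{equation}
Since $D_r=G_r-G_{r+2}$, this proves \eqref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
We follow Ambj{\o}rn and Budd \cite{AB}. Apply Miermont's bijection to
$(Q,-\ell)$, and change the signs of the resulting labels. This is another
bijection onto labelled maps. The vertices of the image $\mathfrak m$ are
those of $Q$ that are not local maxima of $\ell$.

Such a vertex $v$ has a lower neighbour in $\mathfrak m$ if and only if it
has one in $Q$. Indeed, an edge of $\mathfrak m$ with distinct labels runs
along an edge of $Q$. Conversely, if $v$ has both lower and higher
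neighbours in $Q$, then in turning around $v$ we pass from a lower to a
higher one, and also from a higher to a lower one. One of these two faces
supplies an edge of $\mathfrak m$ from $v$ to a lower vertex.

Thus $Q$ and $\mathfrak m$ have the same local minima, meaning vertices with
no lower neighbour. Consider the objects with exactly two local minima $v$
and $v'$, labelled $0$ and $j\ge0$. In either family, the labels are
necessarily $\min(d(v,\cdot),j+d(v',\cdot))$. The maps that occur are those
with $d(v,v')>j$. The quadrangulations that occur are those with $d(v,v')>j$
and $d(v,v')\equiv j\pmod2$, and they are counted by $G_{j+2}$. Hence the
maps with $d(v,v')=r$ are counted by $G_{r+1}-G_{r+2}$, and \eqref{GPhi}
applies.
\end{proof}

\section{The genus expansion: Proof of Theorem \ref{T2}}\label{Sgenus}

Since $\Phi_r=O(t^r)$, \eqref{GPhi} gives $\Phi_r=\sum_{j\ge1}jG_{r+j}$.
Thus $\Phi_r$ has an expansion by genus, as stated. We put $z=t\ga$, and
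regard $\Q[[z,t]]=\Q[[Z,t]]$ as a subring of $\Q[\ga][[t]]$. Since
$\ga^{-2g}=(t/z)^{2g}$, our task is to expand \eqref{Phi} in powers of $t$
with $Z$ fixed.

\subsection{A perturbed oscillator}

Let $\rho:=Z/(1+4Z+Z^2)$, so that $z=\rho(1-3\rho)$. For
$F\in\Q[\ga][u][[\sqrt t]]$, put
\[
 \widehat F(x):=e^{\rho x}F\bigl(\sqrt t\,(x-\rho/t)\bigr)
 \in\Q[\ga][x][[\sqrt t]].
\]
This map is injective. Under it, $tx$ corresponds to $\rho+\sqrt t\,u$, and
$\partial$ to $\rho+\sqrt t\,\partial_u$. We substitute these expressions in
$H$. The terms of order $t^{-1/2}$ cancel because $t\ga=\rho-3\rho^2$, and
$H$ corresponds to
\begin{equation}\label{Hu}
 c_0+(1-4\rho)\,u\partial_u-\rho\,(u^2+\partial_u^2)
 -\sqrt t\,(u\partial_uu+\partial_uu\partial_u),
\end{equation}
with $c_0=-\rho^2(1-4\rho)/t-2\rho$.

To diagonalize the quadratic part, let
\[
 b:=\frac{\partial_u-Zu}{\sqrt{1-Z^2}},\qquad
 b^*:=\frac{u-Z\partial_u}{\sqrt{1-Z^2}}.
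\]
Then $[b,b^*]=1$, and
\begin{equation}\label{ub}
 \sqrt{1-Z^2}\,u=b^*+Zb,\qquad\sqrt{1-Z^2}\,\partial_u=b+Zb^*.
\end{equation}
The operator \eqref{Hu} becomes $c_0-\rho Z+\omega\,(b^*b-\theta V)$, where
\begin{equation}\label{theta}
 \omega=\frac{1-Z^2}{1+4Z+Z^2},\qquad
 \theta=\frac{\sqrt t}{\omega(1-Z^2)^{3/2}},\qquad
 \theta^2=\frac\Theta\ga,
\end{equation}
and
\[
 V=(b^*+Zb)(b+Zb^*)(b^*+Zb)+(b+Zb^*)(b^*+Zb)(b+Zb^*).
\]

We now apply standard perturbation theory, treating $\theta$ and $Z$ as
independent. Grade the algebra generated by $b$ and $b^*$ over $\Q[Z]$ by
$\deg b^*=1$ and $\deg b=-1$. The elements of degree $0$ are the polynomials
in $b^*b$. An element $A$ of degree $j\ne0$ equals $[b^*b,A/j]$. Removing
the terms of non-zero degree order by order, we obtain series $Y=O(\theta)$
and $E$ such that
\begin{equation}\label{normal}
 e^{-Y}(b^*b-\theta V)e^Y=E(b^*b),\qquad
 E(\nu)\in\nu+\theta^2\Q[Z,\nu][[\theta^2]].
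\end{equation}
Only even powers of $\theta$ occur in $E$, since the construction is
invariant under a simultaneous change of sign of $\theta$, $b$ and $b^*$.
The same procedure defines the series $\cE$ of Section \ref{Slocal}. At
$Z=1$ we have $V=2(b+b^*)^3$, and so
\begin{equation}\label{E1}
 E(\nu)\big|_{Z=1}=\cE(\nu),\qquad\gamma=4\theta^2.
\end{equation}

Return to the values \eqref{theta}. As $b\,e^{Zu^2/2}=0$, the series
\[
 F_\nu:=e^Y(b^*)^\nu e^{Zu^2/2}=u^\nu+O(\sqrt t)
\]
is an eigenfunction of \eqref{Hu}, with eigenvalue congruent to $\nu$ modulo
$t$. Hence $\widehat F_\nu$ is a non-zero multiple of $e_\nu$, and
\begin{equation}\label{hE}
 h(\nu)=c_0-\rho Z+\omega E(\nu).
\end{equation}
This holds for all integers $\nu\ge0$, and thus identically in $\nu$.

\subsection{The ratios of eigenvalues}

Write the parts of degree $1$ of $e^{-Y}b^*e^Y$ and $e^{-Y}be^Y$ as
$b^*A(b^*b)$ and $b^*B(b^*b)$. Both are even in $\theta$, and
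$A=1+O(\theta^2)$. Put
\[
 \sigma(\nu):=B(\nu)/A(\nu)\in\theta^2\Q[Z,\nu][[\theta^2]].
\]
Apply $\partial T=tTx$ to $\widehat F_\nu$, and compare the coefficients of
$\widehat F_{\nu+1}$. By \eqref{ub}, this gives
$\Lambda_\nu(B+ZA)=\Lambda_{\nu+1}(A+ZB)$, that is,
\begin{equation}\label{ratio}
 Z_{\nu+1,\nu}=\frac{Z+\sigma(\nu)}{1+Z\sigma(\nu)}.
\end{equation}
The coefficients of both sides are polynomials in $\nu$, so \eqref{ratio}
also holds for negative integers. In the ring $\Q((Z))[[\theta^2]]$, we may
write it as $Z_{\nu+1,\nu}=Ze^{(1-Z)\psi(\nu)}$, with
\[
 \psi(\nu):=\sum_{j\ge1}\frac{(-1)^{j-1}}j\,
 \frac{Z^{-j}-Z^j}{1-Z}\,\sigma(\nu)^j
 \in\theta^2\Q[Z,Z^{-1},\nu][[\theta^2]].
\]

At $Z=1$ we have $[b^*b-\theta V,\,b+b^*]=b^*-b$. Conjugating by $e^Y$ and
taking the part of degree $1$, we find $(E(\nu+1)-E(\nu))(A+B)=A-B$ there.
Consequently,
\begin{equation}\label{psi1}
 \psi(\nu)\big|_{Z=1}=\frac{2\sigma(\nu)}{1+\sigma(\nu)}
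 =1-\cE(\nu+1)+\cE(\nu).
\end{equation}

\subsection{Summation}

Let $k=p-q$. By \eqref{hE} and \eqref{ratio},
\[
 w_{p,q}Z_{p,q}^{\,r}=\frac{Z^{kr}}{k^2}\,\Pi\bigl(p,q,(1-Z)r\bigr),
\]
where
\[
 \Pi(p,q,s):=\frac{(p-q)^2E'(p)E'(q)}{(E(p)-E(q))^2}\,
 \exp\Bigl(s\sum_{\nu=q}^{p-1}\psi(\nu)\Bigr).
\]
Each coefficient of $\Pi$ in $\theta$ is a polynomial in $p,q,s,Z,Z^{-1}$.
Moreover, $\Pi=1$ when $\theta=0$, and also when $p=q$.

By \eqref{theta}, genus $g$ corresponds to the coefficient of $\theta^{4g}$.
For each $k\ge1$ there are $k$ pairs $p\ge0>q$ with $p-q=k$. Hence
$\Phi_r^{(0)}=\sum_kZ^{kr}/k$. For $g\ge1$, we obtain \eqref{closed} with
\begin{equation}\label{Pg}
 P_g(k,s):=\frac1{k^2}\sum_{p=0}^{k-1}[\theta^{4g}]\,\Pi(p,p-k,s).
\end{equation}
The summand is a polynomial divisible by $k$, and summing a polynomial over
$0\le p<k$ produces another factor $k$. Thus $P_g$ is a polynomial.
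\qed

\begin{remark}
Here is the computation behind Example \ref{Etorus}. We have
\[
 V=Z(1+Z)\bigl(b^3+b^{*3}+y\,(b^*bb^*+bb^*b)\bigr).
\]
Put $\tau=\theta^2Z^2(1+Z)^2$ and $\mu=\nu+\frac12$. Up to a term
independent of $\nu$,
\begin{multline*}
 E(\nu)=\mu-3\tau(1+y^2)\mu^2-\tau^2(12+84y^2+40y^3+12y^4)\mu^3\\
 -\tau^2(21+57y^2+14y^3+3y^4)\mu+O(\tau^3).
\end{multline*}
Integrating \eqref{lambda}, we find that $\log Z_{p,q}$ is the increment of
\[
 \mu\log Z+\ga^{-1}A_2\mu^2+\ga^{-2}\bigl(A_1\mu+A_3(\mu^3-\mu/4)\bigr)
 +O(\ga^{-3})
\]
between $\mu=q+\frac12$ and $\mu=p+\frac12$. Here, with
$A_0=(y-3)^4(y+1)^2(Z^{-1}-Z)$,
\begin{gather*}
 A_1=\frac{y^3(18y^2+31y+55)}{A_0},\qquad
 A_2=\frac{y^2(y+7)}{2(y-3)^2(y+1)},\\
 A_3=\frac{y^3(300+255y+171y^2+11y^3-y^4)}{6A_0}.
\end{gather*}
It remains to sum over $p$ as in \eqref{Pg}.
\end{remark}

\section{Local limit law: Proofs of Theorem \ref{T4} and Corollary \ref{C2}}
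\label{Spflocal}

We now regard $z$ as a complex variable in $\mathbb C\setminus[1/12,\infty)$.
We have
\[
 \rho=\frac{1-\sqrt{1-12z}}6,\qquad Z+\frac1Z=\frac1\rho-4.
\]
The second equation has a root of modulus $1$ only if $\rho\in[1/6,1/2]$.
This is impossible, since $\operatorname{Re}\rho<1/6$. Hence $Z$ is analytic
in the slit plane, satisfies $|Z|<1$, and vanishes only at $z=0$. By
Theorems \ref{T1} and \ref{T2}, $D_r^{(g)}$ extends analytically to the same
domain.

Near $z=1/12$, put $\eps:=-\log Z$. From
$\sqrt{1-12z}=(1-Z)^2/(1+4Z+Z^2)$ we obtain
\begin{equation}\label{eps}
 \eps\sim\sqrt6\,(1-12z)^{1/4},\qquad
 \Theta\sim\frac3{32}\,\eps^{-5},\qquad z\to\frac1{12}.
\end{equation}
Write $\Phi_r^{(g)}=\Theta^{2g}\varphi(\eps r,\eps)$, where
$\varphi(s,\eps)=-\log(1-e^{-s})$ if $g=0$, and otherwise
\[
 \varphi(s,\eps):=\sum_{k\ge1}
 P_g\Bigl(k,\frac{1-e^{-\eps}}\eps\,s\Bigr)e^{-ks},\qquad Z=e^{-\eps}.
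\]
This function is analytic for $\operatorname{Re}s>0$ and $\eps$ near $0$.
For each $c>0$, its derivatives in $s$ are bounded on
$\{|s|\ge c,\ |\arg s|\le\pi/4\}$, uniformly for small $\eps$. By
\eqref{E1}, \eqref{psi1} and \eqref{Pg},
\[
 \varphi(s,0)=16^g\,[\gamma^{2g}]\sum_{p\ge0>q}
 \frac{\cE'(p)\cE'(q)}{(\cE(p)-\cE(q))^2}\,e^{-s(\cE(p)-\cE(q))}.
\]
Two differentiations remove the denominator, and the sum then factors:
\begin{equation}\label{phiU}
 \partial_s^2\varphi(s,0)=16^g\,U_g(s).
\end{equation}
The first line of \eqref{main} is a sum of two third differences. Hence
\begin{equation}\label{third}
 D_r^{(g)}=-\Theta^{2g}\eps^3\sum_{j\in\{-1,0\}}\int_{[0,1]^3}
 \partial_s^3\varphi\bigl(\eps(r+j+\tau_1+\tau_2+\tau_3),\eps\bigr)\,d\tau.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T4}]
Since $p_g$ is continuous, it suffices to treat sequences $r=r_n$ with
$r_nn^{-1/4}\to x>0$. We extract $[z^n]D_r^{(g)}$ by Cauchy's formula, along
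a contour of the type used in \cite{FO}. Fix a small $\delta>0$. The contour
consists of the points $z=(1-\zeta/n)/12$ with $\zeta\in\Gamma$ and
$|12z|\le1+\delta$, closed by an arc of the circle $|12z|=1+\delta$.

On the arc, $|Z|$ stays in a compact subset of $(0,1)$. Thus $D_r^{(g)}$ is
bounded there uniformly in $r$, and the arc contributes
$O(12^n(1+\delta)^{-n})$.

On the remaining part, if $\delta$ is small enough, \eqref{eps} gives
$|\arg\eps|\le\pi/4$ and $c|\zeta/n|^{1/4}\le|\eps|\le C|\zeta/n|^{1/4}$. As
$|\zeta|\ge1$, the integrand in \eqref{third} is bounded. Therefore
\[
 |D_r^{(g)}(z)|\le C\,|\zeta/n|^{(3-10g)/4},\qquad
 |1-\zeta/n|^{-n-1}\le Ce^{-c|\zeta|}.
\]
For fixed $\zeta$, \eqref{eps}--\eqref{third} show that
\[
 n^{(3-10g)/4}D_r^{(g)}(z)\longrightarrow
 -2\Bigl(\frac38\Bigr)^{2g}\bigl(\sqrt6\,\zeta^{1/4}\bigr)^{3-10g}\,
 U_g'\bigl(\sqrt6\,x\zeta^{1/4}\bigr).
\]
Since $(8/3)^2\,6^5=55296$, dominated convergence yields
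\[
 [z^n]D_r^{(g)}=12^n\,n^{(10g-7)/4}\Bigl(\frac{t_g}4\,p_g(x)+o(1)\Bigr).
\]
To obtain $\mathbb P(d_n=r)$, we multiply by $4n$, and divide by
$(n+2-2g)^2$ and by the number \eqref{tg} of rooted quadrangulations. The
result is $n^{-1/4}(p_g(x)+o(1))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
By the convergence proved in \cite{BeMi}, $n^{-1/4}d_n$ converges in
distribution to the distance between two independent uniform points of the
Brownian surface. Summing Theorem \ref{T4} over intervals shows that this
law has density $p_g$ on $(0,\infty)$. It has no atom at $0$, because the
limiting profile is a shifted and biased ISE \cite{Chapuy}, which is
absolutely continuous \cite{BMJ}.
\end{proof}

\end{document}
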